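\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MT}{\mathcal{MT}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wU}{\widetilde{U}}

\begin{document}
\title{Motivic unipotent fundamental groupoid of $\mathbb{G}_a\setminus(\mathbb{F}_q+\mathbb{F}_q t)$ and mixed Tate motives over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a global function field and $S$ a finite set of places. We prove that, after a finite extension of constants, all mixed Tate motives over the $S$-integers of $F$ lie in the category generated by the fundamental groupoid of one punctured line. The punctures belong to a finite subgroup $\mathbb{F}_q+\mathbb{F}_qt$ of $\mathbb{G}_a$ and do not depend on the weight. This is a counterpart, for every function field, of theorems of Brown, Deligne and Hirose for particular cyclotomic fields. We construct a quotient of the fundamental group on which Goncharov's coaction is exactly a deconcatenation. It is governed by the incidence geometry of a finite plane, and we show that it is large by a local lemma on angles between subspaces.
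\end{abstract}

\tableofcontents

\section{\textsc{Introduction}}

This paper is concerned with the following question. Let $F$ be a global field, $S$ a finite set of places, and $\MT(\OO_S)$ the category of mixed Tate motives over the $S$-integers of $F$.
\begin{center}
\emph{Is there one finite set $X\subset\PP^1(\overline F)$ such that the motivic fundamental groupoid of $\PP^1\setminus X$\\ generates a category containing $\MT(\OO_S)$?}
\end{center}
A positive answer means that finitely many forms $dz/(z-a)$ produce, by iterated integration, all the periods of $\MT(\OO_S)$ in all weights.

The classical examples come from $\mathbb{G}_m\setminus\mu_N$. This curve generates $\MT(\mathbb{Z}[\mu_N,1/N])$ for $N=1$ by Brown \cite{Br}, for $N=2,3,4,8$ by Deligne \cite{De}, and for all powers of $2$ or of $3$ by Hirose \cite{Hi}. Glanois \cite{Gl} reproved Deligne's theorem through the coaction, and reached subcategories such as $\MT(\mathbb{Z}[1/3])$ by Galois descent. Goncharov \cite{Go1} showed that generation fails, already in weight $2$, when $N\geq5$ is prime.

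If the punctures may vary, much more is known. Kupers, Rudenko and Sierra \cite{KRS} proved Goncharov's universality conjecture: motivic multiple polylogarithms span the Hopf algebra of mixed Tate motives over any number field. They have comparable results in transcendence degree one over a finite field. In these statements the arguments range over the whole field, so neither their number nor their ramification is bounded as the weight grows. Dan-Cohen \cite[Conjecture 2.2.7]{DC} formulated a refinement that controls ramification in bounded weight.

\paragraph{Outlines of the Results.}
We answer the question for all global fields of positive characteristic. Write $\A(\OO_S)$ for the fundamental Hopf algebra of $\MT(\OO_S)$ and $\mathcal{U}_S=\operatorname{Spec}\A(\OO_S)$.

\begin{theo}\label{main}
Let $C$ be a smooth, projective, geometrically connected curve over a finite field, and $S_0$ a finite set of closed points. There are a finite extension $k_0$ of the constant field, a finite set $S\subset C(k_0)$ containing all geometric points of $S_0$, and functions $t,x\in k_0(C)$ with the following property. For every large enough finite extension $k$ of $k_0$, there is a subset $X$ of $k+kt$ such that, over $F=k(C)$:
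\begin{itemize}
\item[$(i)$] In every weight $n$, each element of $\A_n(\OO_S)$ is a $\Q$-linear combination of motivic iterated integrals from $\infty$ to $x$ on $\PP^1\setminus X$.
\item[$(ii)$] The group $\pi_1^{\mathrm{mot}}(\PP^1\setminus X,\infty)$ has a quotient $\mathcal{Q}$ on which the unipotent motivic Galois group acts trivially, and such that the $\mathcal{Q}$-torsor of paths from $\infty$ to $x$ generates exactly $\MT(\OO_S)$. This torsor defines an embedding $\mathcal{U}_S\hookrightarrow\mathcal{Q}$.
\end{itemize}
\end{theo}

\begin{coro}
For every global function field and every finite set $S$ of places, there are a finite extension of constants and a finite set $S'$ of places such that $\A(\OO_S)$ is contained, in all weights, in the span of iterated integrals on one punctured line with good reduction outside $S'$.
\end{coro}

The proofs in \cite{De}, \cite{Gl} and \cite{Hi} single out words on which the coaction is a deconcatenation modulo $2$ or $3$. We keep this aim, but we obtain an exact deconcatenation by imposing the vanishing of all other terms as relations. When $X$ lies in the affine plane $k+kt$, these relations follow from
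\[
\Big[e_b,\sum_{a\in\ell\cap X}e_a\Big]=0\qquad\text{for every line $\ell$ and every }b\in\ell\cap X,
\]
where $e_a$ is the loop around $a$. They are Kohno's holonomy relations \cite{Ko} for a finite plane. The main work is to show that, for one fixed $k$, the algebra they define contains a prescribed free subalgebra (Theorem \ref{free}).

\medskip
\noindent\textsc{Remarks:}
\begin{itemize}
\item[$\cdot$] We do not settle the question for number fields. Our proof uses finite additive subgroups of $F$ and the vanishing of $K_n(F)\otimes\Q$ for $n\geq2$, and neither is available there.
\item[$\cdot$] The theorem gives no explicit basis, and the field $k$ it requires is very large.
\end{itemize}

\paragraph{\textsc{Contents}}
Section 2 recalls mixed Tate motives and iterated integrals over function fields. Section 3 reduces the theorem to a freeness statement and proves the lemma on angles. Section 4 chooses $X$, states the freeness theorem and proves it. The appendix treats genus $0$ and weight $2$ as examples.

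\section{\textsc{Motivic iterated integrals over function fields}}

\paragraph{Tannakian category of mixed Tate motives.}
Let $F$ be a global function field. By Harder \cite{Ha}, $K_n(F)\otimes\Q=0$ for $n\geq2$. So the Tannakian category $\MT(F)$ exists \cite{Le1}, with $\operatorname{Ext}^1(\Q(0),\Q(1))=F^*\otimes\Q$, no other $\operatorname{Ext}^1(\Q(0),\Q(n))$, and no $\operatorname{Ext}^2$. The iterated coproduct, or \emph{symbol}, is therefore an isomorphism
\[
\A_n(F)\cong(F^*\otimes\Q)^{\otimes n}.
\]
For a finite non-empty set $S$ of places, $\MT(\OO_S)$ is the subcategory with Hopf algebra $\A_n(\OO_S)=(\OO_S^*\otimes\Q)^{\otimes n}$, of dimension $(|S|-1)^n$. Enlarging $S$ or extending the constants is injective on these Hopf algebras.

For a place $v$, let $\partial_v:\A_n(F)\to\A_{n-1}(F)$ be the $(n-1,1)$ component of the coproduct followed by $\mathrm{id}\otimes v$. An element $w\in\A_n(F)$ is determined by the numbers
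\begin{equation}\label{detect}
\partial_{v_1}\cdots\partial_{v_n}w=(v_1\otimes\cdots\otimes v_n)(w).
\end{equation}

\paragraph{Fundamental groupoid.}
Let $X\subset F$ be finite and $x\in F\setminus X$. The unipotent torsor of paths from $\infty$ to $x$ on $\PP^1\setminus X$ is a pro-object of $\MT(F)$ (\cite[\S3]{DG}, \cite{Le2}). Put
\[
T=\Q\langle e_a,\ a\in X\rangle,\qquad s=\sum_{a\in X}e_a .
\]
Under the canonical fiber functor, the ring of functions on the torsor is the graded dual of $T/(s)$. A linear form $\xi$ on the degree $n$ part of $T/(s)$ defines a motivic iterated integral $I(\xi)\in\A_n(F)$. In any coordinate $z'$ for which $\infty$, $x$ and the points of $X$ are finite,
\[
I(\xi)=\sum\xi(e_{a_1}\cdots e_{a_n})\,I(\infty';a_1',\dots,a_n';x').
\]

\paragraph{Coaction.}
We use only the weight one part of Goncharov's formula \cite[Theorem 1.2]{Go2} for the coaction on functions on the torsor. With the convention $v(0)=0$, it gives
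\begin{equation}\label{gonch}
\partial_vI(a_0;a_1,\dots,a_n;a_{n+1})=\sum_{i=1}^n\big(v(a_{i+1}-a_i)-v(a_i-a_{i-1})\big)\,I(a_0;a_1,\dots,\widehat{a_i},\dots,a_n;a_{n+1}).
\end{equation}
Goncharov also proves his formula in the $l$-adic realization, over fields that do not contain all $l$-power roots of unity. For $l$ prime to the characteristic, this realization is injective on $\A(F)$ by Kummer theory, so \eqref{gonch} holds in $\A(F)$.

\section{\textsc{Overview}}

\subsection{\textsc{Derivations}}

For a place $v$, define an element $f_v\in T$ and a derivation $D_v$ of $T$ by
\[
f_v=\sum_{a\in X}v(x-a)e_a,\qquad D_v(e_b)=\Big[\sum_{a\neq b}v(a-b)e_a,\ e_b\Big].
\]

\begin{lemm}\label{der}
The coaction at $v$ on the torsor is dual to the operator $\theta_v(w)=D_v(w)+wf_v$ of $T/(s)$. In particular $\partial_vI(\xi)=I(\xi\circ\theta_v)$. On $\pi_1(\PP^1\setminus X,\infty)$ it is dual to $D_v$.
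\end{lemm}
\begin{proof}
Take $z'=1/(z-c)$ with $c\notin X\cup\{x\}$, and put $G_y=\sum_av(y'-a')e_a$. The operator dual to \eqref{gonch} inserts one letter into a word $w$. It is the derivation $e_b\mapsto[G_b,e_b]$ plus $w\mapsto wG_x-G_\infty w$. Let $H=\sum_av(a-c)e_a$. Modulo $s$ we have $G_\infty=-H$ and $G_x=f_v-H$, and $[G_b,e_b]=D_v(e_b)-[H,e_b]$. The terms in $H$ add up to $-[H,w]-wH+Hw=0$. The last claim is the same computation with $\infty$ in place of $x$.
\end{proof}

\subsection{\textsc{The holonomy algebra of a net}}\label{holo}

Let $F=k(C)$ and $S\subset C(k)$. Let $\sigma_0,\sigma_1,\sigma_2$ be independent sections, without common zero, of a line bundle of degree $d$. They define a net $\Pi\cong\PP^2$ of effective divisors. Put
\[
t=\sigma_1/\sigma_0,\qquad x=\sigma_2/\sigma_0 .
\]
Identify $a=\alpha+\beta t\in k+kt$ with the member $\mathsf{D}_a=\operatorname{div}(\sigma_2-\alpha\sigma_0-\beta\sigma_1)$. Then $k+kt$ is the complement in $\Pi(k)$ of a line $\ell_\infty$. For $P\in C$, the members passing through $P$ form a line $\ell_P$.

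Call a member \emph{split} if it is a sum of $d$ distinct points of $C(k)$. Let $X\subset k+kt$ be a set of split members. For a line $\ell$ put $e_\ell=\sum_{a\in\ell\cap X}e_a$.

\begin{defi}
The algebra $\B$ is the quotient of $T$ by the relations
\[
s=0,\qquad[e_b,e_\ell]=0\quad(b\in\ell\cap X),\qquad e_{\ell_P}=0\quad(P\in C(k)\setminus S).
\]
\end{defi}

Each point of $X$ lies on $\ell_P$ for exactly $d$ points $P$, so $\sum_Pe_{\ell_P}=ds$. Hence there is a homomorphism
\begin{equation}\label{Phi}
\Phi:\Q\langle y_P,\ P\in S\rangle\Big/\Big(\sum_{P\in S}y_P\Big)\longrightarrow\B,\qquad y_P\mapsto e_{\ell_P}.
\end{equation}

\begin{lemm}\label{crit}
If $\Phi$ is injective, then statements $(i)$ and $(ii)$ of Theorem \ref{main} hold for $X$.
\end{lemm}
\begin{proof}
Up to $k^*$, the difference $a-b$ depends only on the line joining $a$ and $b$. So $D_v(e_b)$ is a linear combination of the $[e_b,e_\ell]$. Thus $D_v$ maps $T$ into the ideal of relations and induces $0$ on $\B$. Next, $\operatorname{div}(x-a)=\mathsf{D}_a-\operatorname{div}\sigma_0$, and $s=0$ in $\B$. So in $\B$ we have $f_v=e_{\ell_P}$ if $v$ is the valuation at $P\in S$, and $f_v=0$ for every other place. By Lemma \ref{der}, $\theta_v$ acts on $\B$ as right multiplication by $f_v$.

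The class group of $C$ is finite, so $\OO_S^*\otimes\Q$ is the space of divisors of degree $0$ on $S$. Hence $\A_n(\OO_S)$ is dual to the degree $n$ part of the source of $\Phi$. Given $w\in\A_n(\OO_S)$, choose a linear form $\xi$ on $\B_n$ with $\xi\circ\Phi=w$. For all places $v_i$,
\[
\partial_{v_1}\cdots\partial_{v_n}I(\xi)=\xi(f_{v_1}\cdots f_{v_n})=(v_1\otimes\cdots\otimes v_n)(w).
\]
So $I(\xi)=w$ by \eqref{detect}, which proves $(i)$.

The relations of $\B$ are homogeneous Lie elements, and their ideal is stable under all $D_v$ and $\theta_v$. The motivic Lie algebra is generated in weight one. So $\B$ defines a motivic quotient $\mathcal{Q}$ with trivial unipotent action, and a torsor under it. The action on this torsor is by right multiplication through $\Phi$. It factors through $\mathcal{U}_S$ and is faithful on $\mathcal{U}_S$, which proves $(ii)$.
\end{proof}

\subsection{\textsc{Angles}}

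All Euclidean spaces are finite dimensional, and $\pi_W$ is the orthogonal projection onto $W$. For two subspaces, let $\cos(W,W')$ be the supremum of $|\langle u,u'\rangle|$ over $u\in W$ and $u'\in W'$ of norm at most $1$ and orthogonal to $W\cap W'$. It vanishes if and only if $\pi_W$ and $\pi_{W'}$ commute. It is unchanged by tensoring with a Euclidean space, and on an orthogonal direct sum of pairs it is the maximum over the summands. We shall estimate it as follows.
\begin{equation}\label{test}
\parbox{0.85\textwidth}{Let $W_0\subset W\cap W'$ and $\eta<1$. Suppose each $u\in W$ is $u_0+u_1$ with $u_0\in W_0$ and $\|\pi_{W'}u_1\|\leq\eta\|u\|$. Then $W\cap W'=W_0$ and $\cos(W,W')\leq\eta$.}
\end{equation}
Indeed $|\langle u,u'\rangle|=|\langle u_1,u'\rangle|\leq\eta\|u\|\|u'\|$ for every $u'\in W'$ orthogonal to $W_0$.

The next lemma is the source of uniformity in the weight, because the number of subspaces does not enter. Angle criteria of this kind appear in \cite{FNW}, \cite{DJ} and \cite{Ka}. The induction imitates the proof of the Lov\'asz local lemma; see \cite{AKS} for a version of that lemma about dimensions of subspaces.

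\begin{lemm}\label{local}
Let $(W_i)$ be a finite family of subspaces of a Euclidean space, with $\cos(W_i,W_j)\leq3^{-8}$ for $i\neq j$. Suppose that for each $j$ this cosine is nonzero for at most $7$ indices $i$. Then every relation $\sum w_i=0$ with $w_i\in W_i$ is a sum of two-term relations $w-w=0$ with $w\in W_i\cap W_j$.
\end{lemm}
\begin{proof}
Write $\pi_i=\pi_{W_i}$ and $\varepsilon=3^{-8}$. For a set $J$ of indices put $K_J=\bigcap_{i\in J}W_i^\perp$. We prove the following by induction on $|J|$.

\smallskip
\noindent\textsc{Claim:} Let $j\notin J$, and let $y\in W_j$ be orthogonal to $W_j\cap W_i$ for all $i\in J$. Then there is $u\in K_J$ with $\pi_ju=y$ and $\|u\|\leq2\|y\|$.
\smallskip

Let $i_1,\dots,i_r$, with $r\leq7$, be the $i\in J$ such that $\cos(W_i,W_j)\neq0$. Let $J_0$ be the rest of $J$, and $J_p=J_0\cup\{i_1,\dots,i_p\}$. Then $u_0=y$ lies in $K_{J_0}$, and $\|\pi_{i_p}y\|\leq\varepsilon\|y\|$.

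Suppose $u_{p-1}\in K_{J_{p-1}}$ is given. The vector $y'=\pi_{i_p}u_{p-1}$ is orthogonal to $W_{i_p}\cap W_i$ for $i\in J_{p-1}$. By induction there is $u'\in K_{J_{p-1}}$ with $\pi_{i_p}u'=y'$ and $\|u'\|\leq2\|y'\|$. Then $u_p=u_{p-1}-u'$ lies in $K_{J_p}$, and
\[
\|u_p-y\|\leq3\|u_{p-1}-y\|+2\varepsilon\|y\|.
\]
We obtain $u_r\in K_J$ with $\|u_r-y\|\leq3^7\varepsilon\|y\|=\frac13\|y\|$. The vector $y-\pi_ju_r$ satisfies the same hypotheses as $y$ and has norm at most $\frac13\|y\|$. Repeating the construction and summing the geometric series gives $u$, with $\|u\|\leq\frac43\cdot\frac32\|y\|$. This proves the claim.

If moreover $y\in\sum_{i\in J}W_i$, then $\|y\|^2=\langle y,u\rangle=0$. Hence $W_j\cap\sum_{i\in J}W_i=\sum_{i\in J}(W_j\cap W_i)$. The lemma follows by induction on the number of subspaces in the relation.
\end{proof}

\section{\textsc{The split members of a general net}}

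\subsection{\textsc{The set of punctures}}

Let $g$ be the genus of $C$, and put
\[
d=2g+6,\qquad\rho=\frac1{2\,d!}.
\]
Choose a finite set $S$ of geometric points of $C$, containing those of $S_0$, whose cardinality $K$ satisfies
\begin{equation}\label{bigK}
2(\rho K)^{-1/2}<3^{-8}.
\end{equation}
Fix a line bundle $\mathcal{L}$ of degree $d$. For a net $\Pi\subset|\mathcal{L}|$, let $\Delta\subset\Pi$ be the locus of non-reduced members. Let $\wU\to\Pi\setminus\Delta$ be the \'etale $\mathfrak{S}_d$-cover that orders the $d$ points of a member. Let $\wU_P\to\ell_P\setminus\Delta$ be the $\mathfrak{S}_{d-1}$-cover formed by the orderings that begin with $P$.

\begin{lemm}\label{net}
Over the algebraic closure of the constants, a general net has no base point and satisfies:
\begin{itemize}
\item[\textsc{(n1)}] $\ell_P=\ell_{P'}$ for only finitely many pairs $P\neq P'$, and for none with $P\in S$.
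\item[\textsc{(n2)}] $\Delta$ is a curve containing no line.
\item[\textsc{(n3)}] $\wU$ is irreducible.
\item[\textsc{(n4)}] For all but finitely many $P$, the curve $\wU_P$ is irreducible, and $\ell_P$ has a member $P+\mathsf{D}'$ where $\mathsf{D}'$ has one double point and is otherwise reduced.
\end{itemize}
\end{lemm}
\begin{proof}
Let $\mathcal{M}$ be $\mathcal{L}$ or $\mathcal{L}(-P)$. Effective divisors of degree at most $5$ impose independent conditions on $|\mathcal{M}|$. So the non-reduced divisors form an irreducible hypersurface. It is not a hyperplane, since the divisors containing $2R$ and those containing $2R'$ together span $|\mathcal{M}|$ when $R\neq R'$. Outside a subset of codimension $2$ in $|\mathcal{M}|$, its members have one double point and are otherwise reduced. A general pencil meets it only at such members, and the inertia group there is generated by a transposition.

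The monodromy on the points of a divisor is $2$-transitive, because divisors with two distinct marked points form a projective bundle over $C^2$ minus the diagonal. It is therefore the full symmetric group, and the cover of orderings is irreducible. Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jo} now gives \textsc{(n2)} and \textsc{(n3)}. It also gives \textsc{(n4)}, since for a general pair $(\Pi,P)$ the line $\ell_P$ is a general pencil in $|\mathcal{L}(-P)|$. Finally, for fixed $P\neq P'$ the condition $\ell_P=\ell_{P'}$ has codimension $2$ among nets, which gives \textsc{(n1)}.
\end{proof}

Fix such a net, with a basis in which $\sigma_0,\sigma_1$ have no common zero. The lines $\ell_P$ with $P\in S$ are called \emph{special}.

\begin{defi}
For a finite field $k$ over which these data are defined, $X$ is the set of split members that lie neither on $\ell_\infty$, nor on a line $\ell_P=\ell_{P'}$ with $P\neq P'$, nor on two special lines.
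\end{defi}

Choose a finite field $k_0$ over which $\sigma_0,\sigma_1,\sigma_2$ and the points of $S$ are defined. By \textsc{(n1)} and \textsc{(n2)} we may enlarge it so that each special line meets $X$. From now on $k$ is an extension of $k_0$ with $q$ elements. The symbols $O$ and $o$ refer to $q\to\infty$, and depend only on $C$, $S$ and the net.

\subsection{\textsc{Results}}

Give $\R^X$ its standard inner product. A function is \emph{radial at $a\in X$} if it vanishes at $a$ and is constant on $(\ell\cap X)\setminus\{a\}$ for each line $\ell\ni a$. Let $C^\circ$ be the set of $P\in C(k)$ such that $\ell_P$ meets $X$. It contains $S$. For $h:C^\circ\to\R$ put
\[
u_h=\sum_Ph(P)\one_{\ell_P\cap X},\qquad|h|^2=\sum_Ph(P)^2 .
\]

\begin{lemm}\label{equi}
For large $q$, uniformly in all the choices:
\begin{itemize}
\item[$(i)$] A line defined over $k$ that meets $X$ contains between $\rho q$ and $q$ points of $X$.
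\item[$(ii)$] Let $a\neq c$ be in $X$. Let $\varphi,\psi$ be radial at $a$ and at $c$, and vanish on the line $ac$. If $\varphi$ has sum $0$, then $|\langle\varphi,\psi\rangle|\leq o(1)\|\varphi\|\|\psi\|$.
\item[$(iii)$] $\|u_h\|^2\geq\frac12\rho q\,|h|^2$.
\item[$(iv)$] If $h$ has sum $0$ and vanishes on $\mathsf{D}_a$, and $\psi$ is radial at $a$, then $|\langle u_h,\psi\rangle|\leq o(\sqrt q)\,|h|\,\|\psi\|$.
\end{itemize}
\end{lemm}

These four estimates are all that we use about the distribution of $X$. They lead to the following result.

\begin{theo}\label{free}
For all large $q$ the following holds. Let $(z_P)_{P\in S}$ be symmetric operators on a Euclidean space $M_0$ of any dimension, with $\sum z_P=0$. Then there is a $\B\otimes\R$-module containing $M_0$, in which $e_{\ell_P}$ preserves $M_0$ and acts on it as $z_P$ for all $P\in S$. Consequently $\Phi$ is injective.
\end{theo}

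Theorem \ref{main} follows from this and Lemma \ref{crit}. Its corollary follows by taking for $S'$ the places of $S$ together with those of bad reduction of the finite configuration $X\cup\{x,\infty\}$.

\subsection{\textsc{Proofs}}

\paragraph{Proof of Lemma \ref{equi}.}
The curves below lie in finitely many algebraic families, so the Lang--Weil estimates \cite{LW} hold for them uniformly.

$(i)$ Let $\ell$ be a $k$-line through $a\in X$, and $\wU_\ell$ its preimage in $\wU$. All points above $a$ are rational, and each geometric component of $\wU_\ell$ contains one of them. So these components are defined over $k$. If $n_\ell\geq1$ is their number, then
\begin{equation}\label{count}
\#\wU_\ell(k)=n_\ell\,q+O(\sqrt q).
\end{equation}
Hence $\ell$ has at least $q/d!-O(\sqrt q)$ split members, and all but $O(1)$ of them are in $X$. The upper bound holds because $X$ avoids $\ell_\infty$.

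For the other parts we use the usual codegree test for quasirandomness, with fiber products supplying the codegrees, as in \cite{Ta}. Let $N$ be a matrix with bounded entries and with $q+o(q)$ rows and columns. Suppose that all but $o(q)$ rows have sum $q+o(q)$, and that all but $o(q^2)$ pairs of rows have inner product $q+o(q)$. Let $\mathbb{J}$ be the all-ones matrix. The entries of $(N-\mathbb{J})(N-\mathbb{J})^t$ are $O(q)$, and all but $o(q^2)$ of them are $o(q)$. So in operator norm
\begin{equation}\label{quasi}
\|N-\mathbb{J}\|=o(q).
\end{equation}
This remains true if $O(q)$ entries are changed by bounded amounts.

In each case below, a row of $N$ counts the rational points in the fibers of a Galois cover of a fixed curve. Up to $O(1)$, the row sum counts the rational points of that cover, and the inner product of two rows counts those of a fiber product. So it suffices that almost all these covers be geometrically irreducible, and almost all pairs of them linearly disjoint.

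$(ii)$ Index the rows by the lines $\ell\ni a$ and the columns by the lines $\ell'\ni c$, excluding $ac$. Let $N(\ell,\ell')$ be the number of rational points of $\wU$ above $\ell\cap\ell'$. By \textsc{(n3)}, $\#\wU(k)=q^2+O(q^{3/2})$. Summing \eqref{count} over the lines through $a$ shows that $n_\ell=1$ for all but $O(\sqrt q)$ of them.

Projection from $c$ makes $\wU_\ell$ a Galois cover of the pencil of lines through $c$, branched only over the image of $\ell\cap\Delta$. The finitely many lines joining $c$ to $\ell\cap\Delta$ meet $\Delta$ in $O(1)$ points. So, for each row, all but $O(1)$ other rows have a branch locus disjoint from its own. Two Galois covers of $\PP^1$ with disjoint branch loci are linearly disjoint, and \eqref{quasi} follows.

Apart from $O(q)$ entries, $N(\ell,\ell')=d!\,\one_X(\ell\cap\ell')$. By $(i)$, the pairing $\langle\varphi,\psi\rangle$ therefore differs from a form of rank one by $o(1)\|\varphi\|\|\psi\|$. Its second singular value is thus $o(1)$. Its first is $1$, attained at the indicator function of the complement of $ac$. This proves $(ii)$.

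$(iii)$ Index rows and columns by $C(k)$. Let $N(P,Q)$ be the number of rational points of $\wU$ beginning with $P,Q$, and put $N(P,Q)=0$ if $\ell_P=\ell_Q$. For $P$ outside a fixed finite set, the second point of the ordering makes $\wU_P$ an irreducible $\mathfrak{S}_{d-2}$-cover of an open part of $C$. By \textsc{(n4)}, one of its inertia groups contains a transposition. So its inertia groups generate $\mathfrak{S}_{d-2}$, and it has no nontrivial subcover unramified over $C$.

This cover is branched only over the set $\operatorname{Br}(P)$ of points lying on a non-reduced member through $P$. By \textsc{(n2)}, $\operatorname{Br}(P)$ has $O(1)$ elements for every $P$. The relation $Q\in\operatorname{Br}(P)$ is symmetric, so $\operatorname{Br}(P)\cap\operatorname{Br}(P')$ is empty for all but $O(1)$ points $P'$. This gives linear disjointness, and \eqref{quasi}.

Apart from $O(q)$ entries, the off-diagonal part of the Gram matrix of the $\one_{\ell_P\cap X}$ is $N/(d-2)!$. Its diagonal entries are at least $\rho q$ on $C^\circ$, and $\mathbb{J}$ is positive semidefinite. This proves $(iii)$.

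$(iv)$ Index the rows by the $P\in C(k)$ outside $\mathsf{D}_a$, and the columns by the lines $\ell\ni a$. Let $N(P,\ell)$ be the number of rational points of $\wU_P$ above $\ell_P\cap\ell$. Projection from $a$ makes $\wU_P$ a Galois cover of $\PP^1$, irreducible for almost all $P$ by \textsc{(n4)}. Each point of $\Delta$ lies on $\ell_{P'}$ for at most $d$ points $P'$. So almost all pairs of branch loci are disjoint, as in $(ii)$, and \eqref{quasi} holds. Apart from $O(q)$ entries, $N(P,\ell)=(d-1)!\,\one_X(\ell_P\cap\ell)$. Since $h$ has sum $0$, the matrix $\mathbb{J}$ contributes nothing, and $(iv)$ follows using $(i)$. \qed

\paragraph{Proof of Theorem \ref{free}.}
We define the module by relations stronger than those of $\B$, and show that they do not collapse $M_0$. Let $m=\dim M_0$. For $P\in S$, let $(w_{P,j})_{1\leq j\leq m}$ be an orthonormal basis with $z_Pw_{P,j}=\lambda_{P,j}w_{P,j}$. No estimate below depends on $m$ or on the $z_P$.

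\subparagraph{Step 1: letters.}
Define a set $\Omega$ of \emph{letters} lying above $X$. Above a point on no special line there is one \emph{ordinary} letter, of mass $\mu=1$. Above a point $a$ of a special line $\ell_P$ there are $m$ letters $(a,j)$, each of mass $\mu=1/m$, and $(a,j)$ has \emph{type} $(P,j)$. Let $\Omega_{P,j}$ be the set of letters of type $(P,j)$. Two letters \emph{clash} if they have types $(P,i)$ and $(P,j)$ with $i\neq j$.

Let $E=\R^\Omega$, with inner product $\sum\mu\,\varphi\psi$. It contains $\R^X$ isometrically. We also write $\ell$ for the set of letters above $\ell\cap X$. For $B\subset\Omega$, let $\one_B$ be its indicator function and $E_B$ the space of functions supported on $B$. Put $\one=\one_\Omega$.

For a letter $\alpha$ above $a$, partition $\Omega$ into blocks as follows. The letter $\alpha$ and each letter clashing with it are singletons; these include all letters above $a$. On each of the $q+1$ lines through $a$, the remaining letters form one \emph{large block}. Let $V_\alpha\subset E$ be the space of functions constant on blocks, and $\pi_\alpha$ the projection onto it.

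Define a linear form $c_\alpha$ on $V_\alpha$. It is $0$ if $\alpha$ is ordinary. If $\alpha$ has type $(P,j)$ and $\lambda=\lambda_{P,j}$, put
\[
c_\alpha(\one_B)=\begin{cases}
\lambda/q&B=\{\alpha\},\\
0&B\text{ another singleton},\\
\lambda-\lambda/q&B\text{ the large block on }\ell_P,\\
-\lambda/q&B\text{ one of the $q$ other large blocks.}
\end{cases}
\]
In all cases
\begin{equation}\label{czero}
c_\alpha(\one)=0,\qquad c_\alpha(\one_\ell)=0\quad\text{for every non-special line }\ell\ni a .
\end{equation}
Put $Y_{P,j}=\R\one_{\Omega_{P,j}}\oplus\bigoplus_{i\neq j}E_{\Omega_{P,i}}$. For $\alpha$ of type $(P,j)$ this space lies in $V_\alpha$. The restriction $c_{P,j}$ of $c_\alpha$ to it does not depend on $\alpha$: it is $\lambda_{P,j}$ on $\one_{\Omega_{P,j}}$ and $0$ on the other summands.

\subparagraph{Step 2: relations.}
Consider four subspaces, each with a linear map called its \emph{tail}:
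\[
\begin{array}{ll}
L=\bigoplus_\alpha\one_\alpha\otimes V_\alpha\subset E\otimes E,&\one_\alpha\otimes\varphi\mapsto c_\alpha(\varphi)\one_\alpha,\\[3pt]
R=\bigoplus_\alpha V_\alpha\otimes\one_\alpha\subset E\otimes E,&\varphi\otimes\one_\alpha\mapsto c_\alpha(\varphi)\one_\alpha,\\[3pt]
Z=\{u_h:\ h\text{ is constant on }S\}\subset E,&\varphi\mapsto0,\\[3pt]
Y=\bigoplus_{P,j}Y_{P,j}\otimes w_{P,j}\subset E\otimes M_0,\qquad&\varphi\otimes w_{P,j}\mapsto c_{P,j}(\varphi)w_{P,j}.
\end{array}
\]
The space $Z$ contains $\one=u_{1/d}$, each $\one_{\ell_P}$ with $P\in C^\circ\setminus S$, and $\one_{\mathrm{sp}}=\sum_{P\in S}\one_{\ell_P}$.

Put $H_n=E^{\otimes n}\otimes M_0$. A \emph{relation space} of $H_n$ is obtained by placing one of $L,R,Z,Y$ in consecutive tensor factors, and the whole space in all the others. It has a tail with values in $H_{n-1}$. Let $I_n\subset\bigoplus_{p\leq n}H_p$ be spanned by the elements $w-\mathrm{tail}(w)$, for $w$ in a relation space of some $H_p$ with $p\leq n$. Then $I=\bigcup I_n$ is stable under left multiplication by $E$. Put
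\[
M=\Big(\bigoplus_nH_n\Big)\Big/I .
\]
Let $e_a$ act on $M$ as left multiplication by the indicator function of the letters above $a$. The relations $Z$ give $s=0$, and $e_{\ell_P}=0$ for $P\notin S$. If $\alpha$ lies above $b\in\ell$ then $\one_\ell\in V_\alpha$, and $L$ and $R$ show that $\one_\alpha$ commutes with $\one_\ell$. So $M$ is a $\B\otimes\R$-module. The relations $Y$ give $e_{\ell_P}w_{P,j}=\lambda_{P,j}w_{P,j}$. It remains to show that $I\cap M_0=0$.

We shall prove that, for large $q$, any two relation spaces $W,W'$ of $H_n$ satisfy
\begin{equation}\label{good}
\cos(W,W')\leq3^{-8},\qquad\text{and their tails agree modulo $I_{n-1}$ on }W\cap W'.
\end{equation}
We write $\equiv$ for congruence modulo $I_{n-1}$, and omit the tensor factors that are not involved. If $W$ and $W'$ occupy disjoint factors, the cosine is $0$ and both tails are congruent to the result of applying the two tails together. The overlapping cases need two estimates.

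\subparagraph{Step 3: two estimates.}
A line not through $a$ meets each line through $a$ once. So Lemma \ref{equi}$(i)$ gives, for $\psi$ radial at $a$ and $\varphi$ supported on $r$ lines not through $a$,
\begin{equation}\label{transv}
|\langle\varphi,\psi\rangle|\leq\Big(\frac r{\rho q-1}\Big)^{1/2}\|\varphi\|\|\psi\|.
\end{equation}

\begin{lemm}\label{two}
Let $\alpha,\gamma$ be letters above $a,c$. Then $\cos(V_\alpha,V_\gamma)=o(1)$. If $a\neq c$, the intersection $V_\alpha\cap V_\gamma$ is $\langle\one,\one_\ell\rangle$ when the line $\ell=ac$ is not special, and $\R\one+Y_{P,j}$ when both letters have type $(P,j)$. Unless $\alpha$ and $\gamma$ clash, $c_\alpha=c_\gamma$ on $V_\alpha\cap V_\gamma$.
\end{lemm}
\begin{proof}
The case $\alpha=\gamma$ is trivial. If $\alpha$ and $\gamma$ clash on $\ell_P$, then on each $\Omega_{P,i}$ one of the two spaces is everything, so their projections commute on $E_{\ell_P}$. If also $a=c$, the two spaces agree off $\ell_P$, and we are done.

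Let $a\neq c$. Both spaces split along $E_\ell\oplus E_{\Omega\setminus\ell}$. Off $\ell$, an element of $V_\alpha$ is an orthogonal sum of a function radial at $a$ and a function supported on the special line through $a$, if there is one other than $\ell$. The same holds for $V_\gamma$, and these two special lines share no letter. Apply Lemma \ref{equi}$(ii)$ to the radial parts and \eqref{transv} to the mixed terms. Then \eqref{test} holds with $W_0=\R\one_{\Omega\setminus\ell}$ and $\eta=o(1)$.

On $\ell$, we may assume that the letters do not clash. Let $B=\ell$ if $\ell$ is not special, and $B=\Omega_{P,j}$ otherwise. On $\ell\setminus B$ both spaces are everything. On $B$, an element $u$ of $V_\alpha$ is a multiple of $\one_B$ plus a function $u_1$ supported above $a$, with $\|u_1\|\leq2\|u\|$. We have $\|\pi_\gamma u_1\|\leq(\rho q-1)^{-1/2}\|u_1\|$, so \eqref{test} holds with $W_0=\R\one_B$. The last assertion follows from \eqref{czero} and the definition of $c_{P,j}$.
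\end{proof}

\begin{lemm}\label{aver}
Let $B$ be a non-special line $\ell$ meeting $X$, or a set $\Omega_{P,j}$, possibly with the letters above one point removed. Put $V_B=\langle\one,\one_\ell\rangle$, respectively $V_B=\R\one+Y_{P,j}$. For $\psi$ orthogonal to $V_B$,
\[
\sum_{\beta\in B}\mu(\beta)\|\pi_\beta\psi\|^2\leq o(1)\,\mu(B)\|\psi\|^2.
\]
Hence $\one_B\otimes E$ and $\bigoplus_{\beta\in B}\one_\beta\otimes V_\beta$ meet in $\one_B\otimes V_B$, with cosine $o(1)$.
\end{lemm}
\begin{proof}
By Lemma \ref{two}, the projections $\pi_\beta-\pi_{V_B}$ and $\pi_{\beta'}-\pi_{V_B}$ have a product of norm $o(1)$ when $\beta,\beta'$ lie above distinct points. Pairs above the same point have relative mass $O(1/q)$. So the $\mu$-average of these projections has a square of norm $o(1)$. Being symmetric, it has norm $o(1)$ itself.
\end{proof}

\subparagraph{Step 4: the overlapping pairs.}
We check \eqref{good} in all seven cases.

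\medskip
\noindent\textsc{(a)} \emph{$L\otimes E$ and $E\otimes R$.} Both split according to the outer letters $\alpha,\gamma$, with components $V_\alpha$ and $V_\gamma$. The cosine is $o(1)$ by Lemma \ref{two}. The tails of $\one_\alpha\otimes\varphi\otimes\one_\gamma$ are $c_\alpha(\varphi)\one_\alpha\otimes\one_\gamma$ and $c_\gamma(\varphi)\one_\alpha\otimes\one_\gamma$. They are equal unless the letters clash, and in that case $\one_\alpha\otimes\one_\gamma\equiv0$.

\medskip
\noindent\textsc{(b)} \emph{$R\otimes E$ and $E\otimes L$.} The projections commute, and the intersection is $\bigoplus V_\alpha\otimes\one_\alpha\otimes V_\alpha$. Both tails of $\varphi\otimes\one_\alpha\otimes\psi$ are congruent to $c_\alpha(\varphi)c_\alpha(\psi)\one_\alpha$.

\medskip
\noindent\textsc{(c)} \emph{$L$ and $R$ in the same two factors.} Partition $\Omega^2$ into classes. A pair of equal or clashing letters is a class by itself; there both spaces are everything and the tails are equal. Each other class consists of the pairs above distinct points in a set $B$, where $B$ is a non-special line or some $\Omega_{P,j}$. On it, $L$ consists of the functions of the first letter and $R$ of the functions of the second. If $B$ lies above $r$ points, two such functions of mean $0$ have correlation at most $1/(r-1)$ in absolute value. So the cosine is $O(1/q)$, and the intersection is spanned by the indicator function of the class. The class is symmetric, so the two tails of this function are equal.

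\medskip
\noindent\textsc{(d)} \emph{$L\otimes E$ and $E\otimes L$; the case of $R\otimes E$ and $E\otimes R$ is its mirror image.} Fix the first letter $\alpha$ and a block $B$ of $\alpha$. The components are $\one_B\otimes E$ and $\bigoplus_{\beta\in B}\one_\beta\otimes V_\beta$. On an element $\one_\alpha\otimes\one_B\otimes\psi$ of the intersection, the tails are
\[
c_\alpha(\one_B)\,\one_\alpha\otimes\psi\qquad\text{and}\qquad\one_\alpha\otimes\sum_{\beta\in B}c_\beta(\psi)\one_\beta .
\]
If $B$ is large, Lemma \ref{aver} gives cosine $o(1)$ and $\psi\in V_B\subset V_\alpha$. By Lemma \ref{two}, $c_\beta(\psi)=c_\alpha(\psi)$, so both tails are congruent to $c_\alpha(\one_B)c_\alpha(\psi)\one_\alpha$. If $B=\{\beta\}$, one component contains the other. For $\beta=\alpha$ the same formula holds. For $\beta$ clashing with $\alpha$, both tails are congruent to $0$.

\medskip
\noindent\textsc{(e)} \emph{$L$ and $E\otimes Z$; the case of $R$ and $Z\otimes E$ is its mirror image.} We compare $Z$ with $V_\alpha$, for $\alpha$ above $a$. Let $W_0$ be spanned by $\one$ and the $\one_{\ell_P}$ with $P\in\mathsf{D}_a\setminus S$. By \eqref{czero}, $c_\alpha$ vanishes on $W_0$, so the tails agree there.

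Let $u_h\in Z$ and let $\kappa$ be the mean of $h$ on $C^\circ\setminus\mathsf{D}_a$. Let $h'$ equal $h-\kappa$ on that set and $0$ on $\mathsf{D}_a$. Then $|h'|\leq|h|$ and
\[
u_h=d\kappa\,\one+\sum_{P\in\mathsf{D}_a}(h(P)-\kappa)\one_{\ell_P}+u_{h'} .
\]
Since two lines meet once and each point of $X$ lies on $d$ lines $\ell_Q$, we have
\begin{equation}\label{restr}
\|u_{h'}|_{\ell_P}\|^2\leq d\,|h'|^2\qquad\text{for any $h'$ with }h'(P)=0 .
\end{equation}
Now $u_{h'}$ vanishes above $a$. Lemma \ref{equi}$(iv)$ bounds its pairing with radial functions, and \eqref{restr} bounds it on the special line through $a$, if there is one. So $\|\pi_\alpha u_{h'}\|\leq o(\sqrt q)|h|$.

The other terms lie in $W_0$, except at most one, with $P\in S$. As $h$ is constant on $S$, we have $|h(P)|\leq K^{-1/2}|h|$. Also $|\kappa|\leq o(1)|h|$, since $|C^\circ|\to\infty$, and $\|\one_{\ell_P}\|\leq\sqrt q$. By Lemma \ref{equi}$(iii)$, \eqref{test} holds with $\eta=(2/\rho K)^{1/2}+o(1)$. This is less than $3^{-8}$ by \eqref{bigK}.

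\medskip
\noindent\textsc{(f)} \emph{$L$ and $Z\otimes E$; the case of $R$ and $E\otimes Z$ is its mirror image.} Let $W_0$ be spanned by $Z\otimes\one$ and the $\one_{\ell_P}\otimes\one_{\ell_P}$ with $P\in C^\circ\setminus S$. Both tails vanish on $W_0$ by \eqref{czero}. Write $u\in Z\otimes E$ as
\[
u=\one_{\mathrm{sp}}\otimes\psi+\sum_{P\notin S}\one_{\ell_P}\otimes\psi_P,\qquad\text{so that}\quad\|u\|^2\geq\tfrac12\rho q\Big(K\|\psi\|^2+\sum_{P\notin S}\|\psi_P\|^2\Big)
\]
by Lemma \ref{equi}$(iii)$. Subtracting an element of $W_0$, replace $\psi$ by its projection orthogonal to $\one$, and $\psi_P$ by its projection orthogonal to $\langle\one,\one_{\ell_P}\rangle$. Their norms do not increase. By Cauchy--Schwarz and Lemma \ref{aver},
\[
\Big\|\pi_L\sum_{P\notin S}\one_{\ell_P}\otimes\psi_P\Big\|^2\leq d\sum_{P\notin S}\sum_{\beta\in\ell_P}\mu(\beta)\|\pi_\beta\psi_P\|^2\leq o(q)\sum_{P\notin S}\|\psi_P\|^2 .
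\]
For $B=\Omega_{P,j}$ we have $V_B\subset\R\one+E_{\ell_P}$. Since $\psi$ is orthogonal to $\one$ and $\mu(\ell_P)\leq\mu(\Omega\setminus\ell_P)$, its projection to that space has squared norm at most $2\|\psi|_{\ell_P}\|^2$. The special lines share no letter, so Lemma \ref{aver} gives
\[
\|\pi_L(\one_{\mathrm{sp}}\otimes\psi)\|^2=\sum_{P\in S}\sum_{\beta\in\ell_P}\mu(\beta)\|\pi_\beta\psi\|^2\leq(2+o(1))\,q\,\|\psi\|^2 .
\]
Thus \eqref{test} holds with $\eta=2(\rho K)^{-1/2}+o(1)$, which is less than $3^{-8}$ by \eqref{bigK}.

\medskip
\noindent\textsc{(g)} \emph{The three pairs involving $Y$.}

\emph{$Z\otimes M_0$ and $Y$.} Take $W_0=\one_{\mathrm{sp}}\otimes M_0$. The $Y$-tail of $\one_{\mathrm{sp}}\otimes w$ is $\sum_Pz_Pw=0$, so the tails agree. Any $u_h\in Z$ is a multiple of $\one_{\mathrm{sp}}$ plus $u_{h'}$, where $h'$ is $0$ on $S$ and equals $h$ elsewhere. The space $Y$ is supported on the special lines. So \eqref{restr} and Lemma \ref{equi}$(iii)$ give \eqref{test} with $\eta=O(q^{-1/2})$.

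\emph{$L\otimes M_0$ and $E\otimes Y$.} Fix the first letter $\alpha$, above $a$, and compare $V_\alpha\otimes M_0$ with $Y$. Away from a special line through $a$, they meet in $0$ with cosine $o(1)$, by \eqref{transv}. On a special line $\ell_P\ni a$, take the component of $w_{P,j}$. On each $\Omega_{P,i}$ one of $V_\alpha$ and $Y_{P,j}$ contains the other, so the projections commute. If $\alpha$ has type $(P,j)$ the tails are equal. Otherwise both are multiples of $\one_\alpha\otimes w_{P,j}\equiv0$.

\emph{$R\otimes M_0$ and $E\otimes Y$.} Where the second letter is ordinary, $E\otimes Y$ is $0$. Now take the component where the second letter lies in $B=\Omega_{P,i}$ and the vector is $w_{P,j}$. If $i\neq j$, then $E\otimes Y$ is everything there. Its tail is $0$, and the other tail is a combination of elements $\one_\beta\otimes w_{P,j}\equiv0$. If $i=j$, Lemma \ref{aver} gives cosine $o(1)$ and intersection $V_B\otimes\one_B\otimes w_{P,j}$. Write $\psi\in V_B$ as a multiple of $\one$ plus $\varphi\in Y_{P,j}$. The tails of $\psi\otimes\one_B\otimes w_{P,j}$ are $c_{P,j}(\varphi)\one_B\otimes w_{P,j}$ and $\lambda_{P,j}\,\psi\otimes w_{P,j}$. Both are congruent to $\lambda_{P,j}c_{P,j}(\varphi)w_{P,j}$, because $\one\in Z$.

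\subparagraph{Step 5: conclusion.}
Fix $q$ so large that \eqref{good} holds. This choice is independent of $n$, $m$ and the $z_P$. A relation space of $H_n$ shares a tensor factor with at most $7$ others, so Lemma \ref{local} applies to the relation spaces of $H_n$.

We now argue as in the diamond lemma \cite{Be}. Let $n\geq1$ and $y\in I_n\cap M_0$. Write
\[
y\equiv\sum_W\big(w_W-\mathrm{tail}(w_W)\big)\pmod{I_{n-1}},\qquad w_W\in W,
\]
where $W$ runs through the relation spaces of $H_n$. The component of $y$ in $H_n$ vanishes, so $\sum w_W=0$. By Lemma \ref{local} this relation is a sum of two-term relations. By \eqref{good} the sum of the tails then lies in $I_{n-1}$, so $y\in I_{n-1}$. Since $I_0=0$, we get $I\cap M_0=0$. This proves the first assertion of the theorem.

The source of $\Phi$ is the free algebra on $K-1$ of the $y_P$. Let $f$ be a nonzero element of it, homogeneous of degree $n$. Let $M_0$ have as orthonormal basis the words of length at most $n$ in these $K-1$ generators. For each of them let $z_P$ be left multiplication by $y_P$, truncated at length $n$, plus its adjoint. Define the last $z_P$ by $\sum z_P=0$. Applied to the empty word, $f(z)$ has component $f$ in length $n$. So $\Phi(f)$ acts nontrivially on $M$, and $\Phi$ is injective. \qed

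\appendix
\section{Examples}

\subsection{Genus $0$}
Let $F=k(x)$ and $S=\PP^1(k)$, and take $X=k\cup\{\infty\}$ with a constant tangential base point. All differences of finite punctures are roots of unity, so \eqref{gonch} is already a deconcatenation. The iterated integral to $x$ of the word $a_1,\dots,a_n$ has symbol $(x-a_1)\otimes\cdots\otimes(x-a_n)$, and these form a basis of $\A_n(\OO_S)$. On a curve of positive genus, constant punctures only reach symbols in a rational subfield $k(x)$. The plane $k+kt$ provides about $q^2/d!$ punctures against about $q$ points of $C(k)$, and the proof draws on this surplus.

\subsection{Weight $2$}
Let $\gamma,\gamma'\in\OO_S^*$. Let $\xi$ be the form attached to $\gamma\otimes\gamma'$ in Lemma \ref{crit}, and put $\xi_{ab}=\xi(e_ae_b)$. Then
\[
\sum_{a,b}\xi_{ab}\,(x-a)\otimes(x-b)=\gamma\otimes\gamma',\qquad\sum_{a\in\ell\cap X}(\xi_{ab}-\xi_{ba})=0\quad(b\in\ell\cap X).
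\]
For $a\neq b$ put $u_{ab}=(x-a)/(x-b)$, so that $1-u_{ab}=(a-b)/(x-b)$. The second equation cancels the terms in $a-b$, and leaves
\[
\gamma\wedge\gamma'=-\sum_{a\neq b}\xi_{ab}\;u_{ab}\wedge(1-u_{ab})\qquad\text{in }\Lambda^2(F^*\otimes\Q).
\]
Thus the Steinberg relations of the finite set $X\cup\{x,\infty\}$ kill all of $\Lambda^2(\OO_S^*\otimes\Q)$. The corresponding property for cyclotomic numbers is the one that fails for $\mathbb{G}_m\setminus\mu_p$ when $p\geq5$.

\end{document}
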